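\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\pt}{\mathsf{pt}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tch}{\widetilde{\mathrm{ch}}}
\newcommand{\MQJ}{\mathsf{MQJac}}
\newcommand{\QMod}{\mathsf{QMod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}
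\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Descendent curve counting on $S\times E$]{Descendent curve counting on $S\times E$ and quasi-Jacobi forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be any non-singular projective surface and let $E$ be an elliptic curve. We prove that the descendent Pandharipande--Thomas series of $S\times E$ are meromorphic quasi-Jacobi forms, of the weight and index conjectured by Oberdieck and Schimpf. There is no restriction on the curve class or on the insertions. We also prove their first holomorphic anomaly equation and, for toric $S$, their conjecture that stable pairs and $\pi$-stable pairs have the same descendent invariants.

The proof combines a Fourier--Mukai transform with two wall-crossings for virtual classes. One of the walls is obstructed by $\Ext^3$. We cross it in the equivariant derived category, with a stability condition which depends on the torus weights.
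\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
The Huang--Katz--Klemm conjecture \cite{HKK} predicts that the curve counts of an elliptic Calabi--Yau 3-fold are coefficients of Jacobi forms. For reduced classes in the base, Oberdieck and Shen \cite{OSh} deduced the elliptic half of this prediction from a derived equivalence.

Oberdieck and Schimpf \cite{OSc} later proposed that the phenomenon does not depend on the Calabi--Yau condition. On an elliptic 3-fold with $c_3(T_X\otimes\omega_X)=0$, the whole descendent theory of stable pairs should be governed by quasi-Jacobi forms. The basic examples are the products $S\times E$. For $\p^2\times E$ the evidence in \cite{OSc} consists of calculations in degrees $1$ and $2$.

In this paper we prove the quasi-Jacobi property, with both its elliptic and its modular half, for all products $S\times E$, all curve classes and all descendents.

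\subsection{Stable pairs}
Let $S$ be a non-singular projective surface and $E$ an elliptic curve. Write
\[ \pi: X=S\times E\to S,\qquad \sigma=[S\times 0]\in H^2(X). \]
For $H\in H_2(S,\BZ)$, let $P(H,d,m)$ be the moduli space of stable pairs $\CO_X\to F$ \cite{PT} with
\[ \pi_*\ch_2(F)=H,\qquad \sigma\cdot\ch_2(F)=d,\qquad \ch_3(F)=m. \]
Thus $m=\chi(F)+\frac12K_S\cdot H$, and the virtual dimension is $-K_S\cdot H$. The universal sheaf $\BF$ defines descendents and modified descendents of $\gamma\in H^*(X)$:
\[ \ch_k(\gamma)=\int_X \ch_k(\BF-\CO)\,\gamma,\qquad
\tch_k(\gamma)=\ch_k(\gamma)+\tfrac1{24}\ch_{k-2}(\gamma\, c_2(X)). \]
For a polynomial $\tau$ in these classes put
\[ \langle\tau\rangle_H=\sum_{d,m}(-p)^mq^d\int_{[P(H,d,m)]^{\mathrm{vir}}}\tau,
\qquad Z_H(\tau)=\frac{\langle\tau\rangle_H}{\langle1\rangle_0}, \]
where $(-p)^m=i^{2m}p^m$. We have $\langle1\rangle_0=\prod_{n\ge1}(1-q^n)^{-e(S)}$ by \cite{OSc}.

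\subsection{Quasi-Jacobi forms}
Let $G_k(q)$ be the Eisenstein series and let $\QMod=\BC[G_2,G_4,G_6]$. With $D_p=p\frac{d}{dp}$, consider
\begin{gather*}
\Theta=(p^{1/2}-p^{-1/2})\prod_{n\ge1}\frac{(1-pq^n)(1-p^{-1}q^n)}{(1-q^n)^2},\\
\A=D_p\log\Theta,\qquad \wp=-D_p\A-2G_2,\qquad \wp'=D_p\wp .
\end{gather*}
These functions have weights $-1,1,2,3$. The index of $\Theta$ is $\frac12$, and the others have index $0$. The division polynomial $\psi_N=\Theta(p^N)/\Theta(p)^{N^2}$ lies in $\BC[\wp,\wp',G_4]$, as does $G_6$. The bigraded ring
\[ \MQJ=\BC[\Theta^{\pm1},\A,G_2,\wp,\wp',G_4][\psi_2^{-1},\psi_3^{-1},\ldots] \]
consists of meromorphic quasi-Jacobi forms with poles at torsion points. We expand its elements in $\BC((p^{1/2}))[[q]]$.

\begin{thm}\label{thm:main}
Let $S$ be any non-singular projective surface, let $H\in H_2(S,\BZ)$, and let $\gamma_i\in H^*(S)\otimes H^{b_i}(E)$. Then
\[ Z_H\big(\tch_{k_1}(\gamma_1)\cdots\tch_{k_n}(\gamma_n)\big)\in\MQJ . \]
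It is homogeneous of index $\frac12H^2$ and weight $K_S\cdot H+\sum_i(k_i-2+b_i)$.
\end{thm}

These are the weight and index predicted in \cite{OSc}. In particular, every $q$-coefficient of the series is rational in $p^{1/2}$, and $p\mapsto p^{-1}$ acts by the sign $(-1)^{\mathrm{weight}}$. We call $k-2+b$ the weight of a descendent $\ch_k(\gamma)$ with $\gamma\in H^*(S)\otimes H^b(E)$.

\subsection{Holomorphic anomaly}
Put $\xi=\pi^*\pi_*\ch_2(\BF)$. Let $\DD$ be the derivation of the descendent algebra given by
\[ \DD\,\ch_k(\gamma)=\int_X\xi\,\ch_{k-1}(\BF-\CO)\,\gamma\ +\ \ch_{k+1}(\pi^*\pi_*\gamma). \]
The K\"unneth decomposition of the diagonal of $S$ writes the first term as a quadratic expression in descendents. The first anomaly equation conjectured in \cite{OSc} is the following.

\begin{thm}\label{thm:HAE}
For all $S$, $H$ and $\tau$ we have $\displaystyle\frac{d}{d\A}Z_H(\tau)=Z_H(\DD\tau)$.
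\end{thm}

\subsection{$\pi$-stable pairs}
A \emph{fiber sheaf} is a sheaf supported on finitely many fibers of $\pi$. Its slope is $\chi/(\sigma\cdot\ch_2)\in\BQ\cup\{\infty\}$. A pair $s:\CO_X\to F$ with $\dim F\le1$ is \emph{$\pi$-stable} \cite{OSh,OSc} if $F$ has no fiber subsheaf of positive slope, and $\coker(s)$ is a fiber sheaf all of whose quotients have positive slope. Let $\langle\tau\rangle^\pi_H$ be the resulting series. The next statement was also conjectured in \cite{OSc}.

\begin{thm}\label{thm:pi}
If $S$ is toric, then $\langle\tau\rangle_H=\langle\tau\rangle^\pi_H$ for all $H$ and $\tau$.
\end{thm}

Three further predictions of \cite{OSc} are not proved here: the anomaly equation for $d/dG_2$, the precise shape of the denominators, and the case of non-trivial fibrations.

\subsection{Idea of the proof}
As in \cite{OSh}, we pass from stable pairs to $\pi$-stable pairs and apply a derived equivalence. Since $X$ is not Calabi--Yau, Behrend functions are not available. We use instead the wall-crossing for virtual classes of Joyce \cite{J} and Karpov--Moreira \cite{KM}.

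That theory needs $\Ext^3=0$. For curve counts it has therefore been applied to classes all of whose summands are positive on $c_1(X)$, see \cite{AJ}. Fiber sheaves violate this condition. Our remedy is to work with $\BC^*$-equivariant objects and to let the slope depend on the weights, so that tensoring with $\omega_X$ lowers the slope. The invariant part of $\Ext^3$ then vanishes. Summing over all weights turns the wall-crossing terms into a residue at infinity, whose non-equivariant limit is found by a degree count. A different equivariant method, for 3-folds with trivial canonical bundle, appears in \cite{KLT}.

The Fourier--Mukai transform takes $\pi$-stable pairs to $2$-dimensional sheaves. On these, $p\mapsto pq$ is realized by tensoring with a line bundle, which changes the stability condition. For del Pezzo $S$ we show that each wall in between only re-expands a rational function. This mechanism is taken from Beentjes, Calabrese and Rennemo \cite{BCR}, and the polynomiality argument for descendents follows \cite{AJ}. The outcome is the elliptic transformation law in all classes, reduced or not.

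Modularity comes from Gromov--Witten theory \cite{OPi,PP}. Finally, degenerations and the classification of surfaces reduce the general case to toric del Pezzo surfaces.

\subsection{Plan of the paper}
Section~\ref{sec:wc} states the wall-crossing formula. Theorem~\ref{thm:pi} is proved in Section~\ref{sec:pi}, and the elliptic transformation law in Section~\ref{sec:FM}. Theorems~\ref{thm:main} and~\ref{thm:HAE} are proved for toric del Pezzo surfaces in Section~\ref{sec:GW} and for all surfaces in Section~\ref{sec:all}.

\subsection{Conventions}
The ground field is $\BC$ and cohomology is rational. Degrees of classes on moduli spaces are complex degrees. We often omit $\pi^*$. In an exponential $e^\tau$ of insertions, the coefficients of $\tau$ are nilpotent formal variables.

\section{Wall-crossing for virtual classes}\label{sec:wc}

\subsection{The formula}
Let $\mathfrak M$ be the stack of objects of $D^b(X)$, and $\mathfrak M^{\mathrm{rig}}$ its rigidification by scalars. The homology of $\mathfrak M^{\mathrm{rig}}$ is a Lie algebra \cite{J}. Let $\varphi$ be a tautological class which is unchanged when the universal complex is twisted by a line bundle from $\mathfrak M$. After lifting $a$ and $b$ to $\mathfrak M$, the bracket is given by
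\begin{multline}\label{eq:bracket}
\langle[a,b],\varphi\rangle=[z^{-1}]\,\Big\langle a\otimes b,\ \varphi(e^zU_1+U_2)\\
\cdot e\big(\RHom(e^zU_1,U_2)+\RHom(U_2,e^zU_1)\big)\Big\rangle .
\end{multline}
Here $U_1,U_2$ are the universal complexes, $e^z$ is a line bundle with first Chern class $z$, and the Euler class is expanded in $z^{-1}$.

We meet walls of one kind only. The semistable objects on the wall lie in an abelian category and have an additive invariant $r\in\{0,1\}$. Those with $r=0$ are sheaves, up to a fixed shift, so $H^0(-\otimes\CO(k))$ for $k\gg0$ is a framing functor for them. The two adjacent stability conditions move the slope of the objects with $r=1$ slightly up or down. Let $\PP^\pm$ be the sum of the virtual classes of the resulting moduli spaces with $r=1$.

\begin{thm}[\cite{J,KM}]\label{thm:wc}
Assume that:
\begin{enumerate}
\item[(i)] the stacks of semistable objects on the wall and on its two sides have finite type and proper good moduli spaces, and the adjacent Harder--Narasimhan filtrations define $\Theta$-stratifications;
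\item[(ii)] $\Ext^3(U,U)=0$ for every semistable $U$ on the wall.
\end{enumerate}
Then the semistable stacks with $r=0$ determine homology classes $\epsilon_w$, where $w$ is the class of the objects, of degree $1-\chi(w,w)$. On tautological classes,
\[ \PP^+=\exp\Big(\pm\ad\sum_w\epsilon_w\Big)\PP^- . \]
\end{thm}

Insertions of non-algebraic classes are covered by the appendix of \cite{KM}. We absorb the universal sign into $\epsilon_w$. The classes $\epsilon_w$ are compatible with tensoring by line bundles. Condition (i) holds if the semistable objects on the wall form a GIT quotient stack with projective quotient, and the perturbation is given by a determinant line bundle \cite{HL}.

The theorem is proved for general abelian categories. We also apply it to objects equivariant for $\T=\BC^*$, where $\RHom$ and $\chi$ are replaced by their invariant parts. Only finitely many weights occur in a given class, so one may equally work on the proper orbifold $[X/\mu_N]$ with $N\gg0$.

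\subsection{Two remarks}\label{ss:remarks}
For rational $S$ we regard a pair as a complex $I=[\CO_X\to F]$ and do not fix its determinant. This multiplies the moduli space and its virtual class by $\Pic^0(X)\cong E$. To recover the usual integrals we form descendents with $e^{-c_1(I)}\ch(I)$ and insert the point class of $\Pic^0(X)$, which is a product of two odd descendents. Both steps are left implicit.

Suppose translation by $E$ acts with finite stabilizers on a proper moduli space of pairs of virtual dimension $0$. The virtual class is then pulled back from the quotient, so it vanishes; compare \cite[Section 2]{OSc}. The stabilizers are finite whenever $H\neq0$ or $m\neq0$.

\section{$\pi$-stable pairs and the equivariant wall}\label{sec:pi}

\subsection{Interpolation}
In this section $S$ is toric. Let $\delta>0$.

\begin{defn}
A pair $s:\CO_X\to F$ with $\dim F\le1$ is $\delta$-semistable if all fiber subsheaves of $F$ have slope $\le\delta$, and $\coker(s)$ is a fiber sheaf all of whose quotients have slope $\ge\delta$.
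\end{defn}

Fix $(H,d,m)$. The Euler characteristic of a subscheme of dimension $\le1$ and bounded degree is bounded below. A quotient of $F$ is an extension of a quotient of $\coker(s)$ by the structure sheaf of such a subscheme. Hence there is a constant $c$, independent of $\delta$, which bounds from above the Euler characteristics of $\coker(s)$ and of all subsheaves of $F$. So there are finitely many walls. Large $\delta$ gives stable pairs and small $\delta$ gives $\pi$-stable pairs.

Take the polarization $\sigma+NL$, with $L$ ample on $S$ and $N>c/\delta$. A sheaf with $\chi\le c$ which is not a fiber sheaf then has slope $<\delta$. For $N\gg0$ our condition is therefore Le Potier's semistability of pairs, which has projective GIT quotients \cite{Lin}. The one exception is $H=0$ with $F$ itself of slope $\delta$. There $F$ is semistable, $s$ is arbitrary, and the quotient is the moduli space of $F$. Since $F$ is pure, the pair is recovered from $I$ by $h^0(I^\vee)=\CO_X$, also in families, as in \cite{PT,OSc}.

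We have $\Hom(I,\omega_X)=0$. The triangle $F[-1]\to I\to\CO_X$ and Serre duality give
\begin{equation}\label{eq:ext3}
\Ext^3(I,I)^\vee=\Hom(I,I\otimes\omega_X)=\Hom(\coker(s),F\otimes\omega_X).
\end{equation}
This vanishes off the walls, and we obtain series $\langle\tau\rangle^\delta_H$. From now on we fix a wall $\delta$, and a stable sheaf $F_0$ of slope $\delta$ on a fiber. The objects of rank $0$ on the wall are the $Q[-1]$, with $Q$ a semistable fiber sheaf of slope $\delta$.

\subsection{Perturbing by the weights}
Choose a general subtorus $\T=\BC^*$ acting on $S$, with equivariant parameter $t$. Its fixed points $x$ are isolated, and $\omega_S$ has weight $\kappa_x\neq0$ at $x$.

Let $Q$ be an equivariant semistable fiber sheaf of slope $\delta$ supported over $x$. It is an iterated extension of stable bundles on $x\times E$, each of a single weight. Let $\alpha_j$ be the number of factors of weight $j$. We call $\alpha=(\alpha_j)$ the class of $Q$ and put
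\[ |\alpha|=\sum_j\alpha_j,\qquad \ell(Q)=-\frac{1}{\kappa_x|\alpha|}\sum_jj\,\alpha_j . \]
The normalization is chosen so that $\ell(Q\otimes\omega_X)=\ell(Q)-1$.

Let $\lambda=(\lambda_x)$ be rational numbers. An equivariant $\delta$-semistable object is \emph{$\lambda$-semistable} if, for every $x$, its equivariant subobjects $Q[-1]$ of the above type satisfy $\ell(Q)\le\lambda_x$, and its quotients of this type satisfy $\ell(Q)\ge\lambda_x$.

\begin{lemma}\label{lem:smooth}
If $U$ is $\lambda$-semistable, then $\Ext^3(U,U)^{\T}=0$.
\end{lemma}
\begin{proof}
In rank $1$, a non-zero element of the dual space is an equivariant map $\coker(s)\to F\otimes\omega_X$, by \eqref{eq:ext3}. Its image is semistable of slope $\delta$. Let $Q\neq0$ be the summand of the image over some $x$. As a quotient of $\coker(s)$ it has $\ell(Q)\ge\lambda_x$. As a subsheaf of $F\otimes\omega_X$ it has $\ell(Q)\le\lambda_x-1$, a contradiction. The argument in rank $0$ is the same.
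\end{proof}

Equivariant $\delta$-semistable objects of a given class again form a GIT quotient stack with projective quotient. The perturbation by $\lambda$ is an additive function on equivariant $K$-theory, so it comes from a determinant line bundle. Hence Theorem~\ref{thm:wc} applies as $\lambda$ varies.

For $\lambda\ll0$ and $\lambda\gg0$ we obtain the $\T$-fixed loci of the moduli spaces just below and just above $\delta$. Let $\PP^-$ and $\PP^+$ be their virtual classes. Raising one $\lambda_x$ at a time gives
\begin{equation}\label{eq:graded}
\PP^+=\prod_xg_x\cdot\PP^-,\qquad
g_x=\prod_{\lambda_x}\exp\Big(\ad\sum_{\ell(\alpha)=\lambda_x}\epsilon_\alpha\Big),
\end{equation}
where the second product is ordered. Each $\alpha$ has finitely many decompositions. So the Baker--Campbell--Hausdorff formula gives
\[ g_x=\exp\Big(\ad\sum_\alpha\eta_\alpha\Big), \]
with $\eta_\alpha$ of degree $1-\chi(\alpha,\alpha)^\T$.

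Let $\alpha[j]$ be the twist of $\alpha$ by the character of weight $j$. Twisting changes all values of $\ell$ by the same constant, and so preserves their order. Therefore \emph{$\eta_{\alpha[j]}$ is the twist of $\eta_\alpha$}. If all weights of one sheaf are far from all weights of another, the invariant $\RHom$ complexes between them vanish, and so does the bracket \eqref{eq:bracket}. For fixed $|\alpha|$, only finitely many $\eta_\alpha$ are therefore non-zero up to twist.

\subsection{Summing over the weights}
For a homology class $b$ of equivariant objects $U$ and an equivariant descendent $\varphi$, write
\[ b\{\varphi\}=\big\langle b,\ \varphi\cdot e(\RHom(U,U)^{\mathrm{mov}})\big\rangle . \]
By virtual localization \cite{GP}, $\PP^\pm\{\tau\}$ is the equivariant integral of $\tau$ over the whole moduli space. It is a polynomial in $t$.

For $n\ge1$ define an operator on non-equivariant descendents by
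\[ (R_n\tau)(I)=[z^{-1}]\ \tau(I-ne^zF_0)\sum_{k\ge0}k!\,\ch_k\big(\RHom(F_0,I)\big)z^{-k-1}. \]
The $R_n$ commute, because $\chi(F_0,F_0)=0$. Also $R_n(1)=-\chi(F_0)\neq0$.

\begin{lemma}\label{lem:resum}
There is an operator $R_\alpha$ on equivariant descendents with
\[ \sum_{j\in\BZ}[\eta_{\alpha[j]},b]\{\tau\}=b\{R_\alpha\tau\} \]
for all classes $b$ of pairs. Its coefficients are polynomials in $t$. At $t=0$ it is a constant multiple of $R_{|\alpha|}$.
\end{lemma}
\begin{proof}
Consider the equivariant Euler class of the full cross terms,
\[ \mathsf E(z)=e\big(-\RHom(e^zQ,I)-\RHom(I,e^zQ)\big). \]
Evaluate $\tau(I-e^zQ)\,\mathsf E(z)$ on $\eta_\alpha\{\,\cdot\,\}\otimes b\{\,\cdot\,\}$. The result is a rational function of $z$ with poles in $\BZ t$. By \eqref{eq:bracket}, its residue at $z=0$ is $[\eta_\alpha,b]\{\tau\}$. Twisting $Q$ by weight $j$ replaces $z$ by $z+jt$. Hence the sum over $j$ is the sum of all residues, which is the coefficient of $z^{-1}$ in the expansion at $z=\infty$.

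Near the fiber over $x$ the bundle $\omega_X$ is a character of weight $\kappa_x$. With $W=\RHom(Q,I)$, Serre duality gives
\begin{align*}
\pm\,\mathsf E(z)&=\frac{e(e^{\kappa_xt-z}W)}{e(e^{-z}W)}\\
&=1-\kappa_xt\sum_{k\ge0}k!\,\ch_k(W)z^{-k-1}+t^2(\cdots),
\end{align*}
where the sign is $(-1)^{\chi(Q)}$. By Grothendieck--Riemann--Roch and the equivariant K\"unneth formula, every coefficient is a polynomial in $t$ and in the descendents of $Q$ and of $I$. We define
\[ R_\alpha\tau=[z^{-1}]\ \eta_\alpha\big\{\tau(I-e^zQ)\,\mathsf E(z)\big\}. \]

Let $\varphi$ be a monomial of degree $k\ge0$ in the descendents of $Q$. Since $\chi(Q,Q)=0$, the degree of $\eta_\alpha$ gives
\[ \eta_\alpha\{\varphi\}\in\BQ\,t^{k-1}. \]
The leading term $1$ of $\pm\mathsf E$ does not contribute to $R_\alpha$, because $\tau(I-e^zQ)$ is polynomial in $z$. All other terms are divisible by $t$. So $R_\alpha$ has no pole at $t=0$. In the limit only the linear term of $\mathsf E$ survives, and only with $k=0$. This means that $Q$ is replaced by its numerical class $|\alpha|F_0$, which yields a multiple of $R_{|\alpha|}$.
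\end{proof}

\subsection{Proof of Theorem~\ref{thm:pi}}
Let $y=(-p)^{\chi(F_0)}q^{\sigma\cdot\ch_2(F_0)}$. Apply Lemma~\ref{lem:resum} to \eqref{eq:graded} and set $t=0$. We find numbers $N_n$, independent of $H$ and $\tau$, such that
\[ \langle\tau\rangle_H^{\delta+}=\Big\langle\exp\Big(\sum_{n\ge1}N_ny^nR_n\Big)\tau\Big\rangle_H^{\delta-}. \]
For $H=0$ and $\tau=1$ this reads
\[ \langle1\rangle_0^{\delta+}=\exp\Big(-\chi(F_0)\sum_nN_ny^n\Big)\langle1\rangle_0^{\delta-}. \]
Both brackets have constant term $1$, and both are independent of $p$ by Section~\ref{ss:remarks}. Hence all $N_n$ vanish, and no wall changes the invariants. \qed

\section{The derived equivalence}\label{sec:FM}

\subsection{Overview}
In this section $S$ is a del Pezzo surface and $h=-K_S$. We prove the following form of the elliptic transformation law.

\begin{prop}\label{prop:elliptic}
For every $H$ and $\tau$ there is an $N$ such that
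\[ \langle\tau\rangle^\pi_H\in\Theta^{H^2}\psi_N^{-N}\cdot\BC((q^{1/2}))[\A,\wp,\wp']. \]
Moreover $\frac{d}{d\A}\langle\tau\rangle^\pi_H=\langle\DD\tau\rangle^\pi_H$.
\end{prop}

\subsection{Two-dimensional sheaves}
The class $v=(r,D,D',m,d)$ of a torsion sheaf $\CG$ on $X$ is defined by
\[ \ch(\CG)=(D+m\,\pt)+\sigma\,(r+D'-d\,\pt), \]
with $D,D'\in H^2(S)$ and $\pt\in H^4(S)$. We consider pure $2$-dimensional sheaves with $r\in\{0,1\}$ and $h\cdot D\le h\cdot H$. The support is the preimage of a curve in $|D|$, together with one section $S\times e$ if $r=1$.

We call such a sheaf $V$ \emph{vertical} if $r=0$. Its slope is the triple
\[ (\mu,\nu,\nu')(V)=\frac{1}{h\cdot D}\,(h\cdot D',\ m,\ -d), \]
and triples are ordered lexicographically. The coefficients of a curve $C\subset S$ in $D$ and $D'$ are the rank and the degree of $V$ on the fiber over the generic point of $C$, counted with multiplicity. So $\mu$ is an average of slopes on fibers.

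\begin{defn}
Let $\mathbf t=(\theta,\delta,\delta')\in\BQ^3$. The sheaf $\CG$ is $\mathbf t$-semistable if its vertical subsheaves have slope $\le\mathbf t$ and its vertical quotients have slope $\ge\mathbf t$. We define $\theta$- and $(\theta,\delta)$-semistability in the same way, using only the first one or two entries.
\end{defn}

The notion of $\theta$-semistability changes only at the \emph{walls} $\theta\in\frac1{n_0}\BZ$, where $n_0=(h\cdot H)!$. For a wall $\theta$ put $\theta^\pm=\theta\pm\frac1{2n_0}$. A $\theta$-semistable vertical sheaf has $D'=\theta D$.

Let $\Phi$ be the Fourier--Mukai transform along $E$, with $\Phi(\CO_X)=\CO_{S\times0}[-1]$, and let $\Psi=\Phi^{-1}[-1]$. We use the following facts \cite{BM}. Both functors send a sheaf to a complex in degrees $0$ and $1$. For every sheaf $\CG$ we have $\Phi^0\Psi^0\CG=\Phi^1\Psi^1\CG=0$, and there is an exact sequence
\begin{equation}\label{eq:WIT}
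0\to\Phi^1\Psi^0\CG\to\CG\to\Phi^0\Psi^1\CG\to0 .
\end{equation}
On a fiber, the transform of a sheaf lies in degree $0$ if and only if all its Harder--Narasimhan slopes are positive. It lies in degree $1$ if and only if they are all $\le0$.

\begin{lemma}\label{lem:FM}
The functor $\Phi[1]$ identifies the $\pi$-stable pairs with invariants $(H,d,m)$, twisted by $\Pic^0(X)$, with the $0^+$-semistable sheaves of class $(1,H,0,m,d)$.
\end{lemma}
\begin{proof}
On even cohomology $\Phi[1]$ sends $a+\sigma a'$ to $-a'+\sigma a$. This gives the class.

Let $I$ be $\pi$-stable. We have $\Phi^0(h^0I)\subset\Phi^0(\CO_X)=0$ and $\Phi^1(h^1I)=0$, so $\CG=\Phi(I)[1]$ is a sheaf. Let $V\subset\CG$ be supported over a curve in $S$. Then $\Psi^0V$ is a torsion subsheaf of $h^0I$, so it vanishes. Hence $V$ has slopes $\le0$ on the fibers over generic points of curves. In particular, if $\dim V\le1$ then $V$ is a fiber sheaf. In that case $\Psi V=Q[-1]$, where $Q$ has positive slopes, and $\Hom(V,\CG)=\Hom(Q,F)=0$. So $\CG$ is pure and its vertical subsheaves have $\mu\le0$. If $V$ is a vertical quotient of $\CG$, then $\Psi^1V$ is a quotient of the fiber sheaf $h^1I$. Thus $\mu(V)>0$.

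Conversely, let $\CG$ be $0^+$-semistable, with maximal vertical subsheaf $V$, and let $I=\Psi\CG$. By semistability $\Psi^0V$ is a fiber sheaf. It vanishes by \eqref{eq:WIT} and purity. So $h^0I$ embeds in $\Psi(\CG/V)$, which is torsion free of rank $1$. By \eqref{eq:WIT} and the condition on quotients, $h^1I$ is a fiber sheaf with positive slopes. Hence $h^0I$ is the ideal sheaf of a subscheme of dimension $\le1$, twisted by some $L\in\Pic^0(X)$. The map $h^0I\to L$ extends to $I$, since $\Ext^2(h^1I,L)=0$ by Serre duality. Its cone is a sheaf $F$. For a fiber sheaf $Q$ with positive slopes we get $\Hom(Q,F)=\Hom(\Phi Q,\CG)=0$.
\end{proof}

\subsection{A Bogomolov inequality}
Consider the additive function
\[ \Delta_\theta(v)=d+\theta m . \]

\begin{lemma}\label{lem:bog}
Let $\CG$ be $\theta$-semistable. If $r=0$ then $\Delta_\theta(\CG)\ge0$. If $r=1$ then
\[ \Delta_\theta(\CG)\ge-\tfrac12\big(|h\cdot(D'-\theta D)|+h\cdot D\big)^2 . \]
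\end{lemma}
\begin{proof}
Let $U$ be a general stable bundle of slope $\theta$ on $E$, and let $a$ be its rank. Consider the fiber over the generic point of a curve in $S$. On it, vertical subsheaves of $\CG$ have slopes $\le\theta$ and vertical quotients have slopes $\ge\theta$. Only finitely many curves, and finitely many stable factors of slope $\theta$, occur. So $U$ has no maps to the subsheaves, and $\CG$ has no maps to $U$ on this fiber.

By purity and Serre duality, $W=\pi_*(\CG\otimes U^\vee)$ is therefore torsion free and $R^1\pi_*(\CG\otimes U^\vee)$ has finite length. From
\[ \ch R\pi_*(\CG\otimes U^\vee)=a\big(r+(D'-\theta D)-\Delta_\theta\,\pt\big) \]
we obtain $a\Delta_\theta\ge-\ch_2(W)$. If $r=0$ then $W=0$ and we are done.

If $r=1$, let $J$ be the quotient of $\CG$ by its maximal vertical subsheaf. It is a torsion free sheaf of rank $1$ on $S\times e$. Multiplication by the equation of the curve in $|D|$ gives $J(-D)\subset\CG$. Thus $J(-D)^{\oplus a}\subset W\subset J^{\oplus a}$. The Harder--Narasimhan slopes of $W$ with respect to $h$ then differ from their mean $h\cdot(D'-\theta D)$ by at most $h\cdot D$. By the Bogomolov and Hodge inequalities, a factor of rank $a_i$ and slope $\mu_i$ has $\ch_2\le a_i\mu_i^2/2h^2$. Now sum over the factors.
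\end{proof}

\subsection{Moduli spaces}

\begin{lemma}\label{lem:GIT}
Fix $v$ and $\theta$, and let $\delta$ range over a bounded interval. There is an $\varepsilon_0>0$ with the following property. For $0<\varepsilon<\varepsilon_0$, a sheaf of class $v$ is $(\theta,\delta)$-semistable if and only if it is semistable for the slope $\mu+\varepsilon\nu$ with threshold $\theta+\varepsilon\delta$. The cases of equality also agree.
\end{lemma}
\begin{proof}
Call the second condition $\varepsilon$-semistability.

\smallskip\noindent\textbf{Step 1.} Suppose $\CG$ is $\varepsilon$-semistable but not $\theta$-semistable. Its Harder--Narasimhan filtration for $\mu$ has a $\theta$-semistable factor $\CG_0$, possibly zero, and $\mu$-semistable vertical factors $V_i$ of slopes $\theta+y_i\neq\theta$. Those with $y_i>0$ come before $\CG_0$ and the others after it. Put $a_i=h\cdot D_i$ and $y=\max|y_i|$. Then $y$ is bounded away from $0$, because the denominators of the slopes are bounded.

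Consider the numbers $a_iy_i+\varepsilon(m_i-\delta a_i)$. By $\varepsilon$-semistability, their initial sums over the factors with $y_i>0$ are $\le0$, and their final sums over the factors with $y_i<0$ are $\ge0$. Summation by parts gives
\[ -\sum_iy_i(m_i-\delta a_i)\ge\frac1\varepsilon\sum_ia_iy_i^2\ge\frac{y^2}\varepsilon . \]
By Lemma~\ref{lem:bog} we have $\Delta_\theta(V_i)\ge-y_im_i$ and $\Delta_\theta(\CG_0)\ge-c(1+y)^2$. Hence
\[ \Delta_\theta(v)\ge y^2/\varepsilon-c'(1+y)^2, \]
with constants independent of $\CG$ and $\varepsilon$. This is impossible for $\varepsilon$ below some $\varepsilon_0\le1$. So $\varepsilon$-semistability implies $\theta$-semistability, and hence $(\theta,\delta)$-semistability.

\smallskip\noindent\textbf{Step 2.} Suppose a saturated vertical subsheaf or a vertical quotient $V$ of an $\varepsilon$-semistable sheaf attains the threshold. The associated graded sheaf is $\varepsilon$-semistable, and has $V$ both as a subsheaf and as a quotient. Step 1 gives $(\mu,\nu)(V)=(\theta,\delta)$.

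\smallskip\noindent\textbf{Step 3.} Let $\CG$ be $(\theta,\delta)$-semistable. A saturated subsheaf or a quotient which destabilizes $\CG$ for some $\varepsilon<1$ also does so for $\varepsilon=1$. By Grothendieck's lemma these have finitely many classes. So $\CG$ is $\varepsilon$-semistable for small $\varepsilon$. If it ceased to be so below $\varepsilon_0$, one of them would attain the threshold at that value, contrary to Step 2.
\end{proof}

Let $B$ be a direct sum of line bundles $\CO_X(a\sigma\pm h)$, with equally many of each sign. Consider the $B$-twisted Hilbert polynomial for the polarization $\varepsilon\sigma+h$. For a vertical sheaf, the linear coefficient of the reduced polynomial is an increasing affine function of $\mu+\varepsilon\nu$. For fixed $(\mu,\nu)$, the constant coefficient is an increasing affine function of $\nu'$. Varying the coefficients of $\sigma$ and $\sigma h$ in $\ch(B)/\operatorname{rk}B$ realizes any threshold. By Lemma~\ref{lem:GIT}, $\mathbf t$-semistability in class $v$ is therefore twisted Gieseker semistability, and it has projective GIT quotients \cite{GRT}.

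Let $\CG$ be $\mathbf t$-semistable. The image of a non-zero map $\CG\to\CG\otimes\omega_X$ is vertical, because $H^0(\omega_S)=0$. Its slope is $\ge\mathbf t$. Its slope is also $<\mathbf t$, since tensoring with $\omega_X$ preserves $\mu$ and lowers $\nu$ by $1$. Hence $\Ext^3(\CG,\CG)=0$, and Theorem~\ref{thm:wc} applies at every $\mathbf t$.

\begin{lemma}\label{lem:ends}
Let $\theta$ be a wall and let $r=1$.
\begin{enumerate}
\item For fixed $v$, $(\theta,\delta)$-semistability agrees with $\theta^+$-semistability for $\delta\gg0$, and with $\theta^-$-semistability for $\delta\ll0$.
\item For fixed $\delta,D,D'$ and $\Delta_\theta$, there are $(\theta,\delta)$-semistable sheaves for only finitely many $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\CG$ be $(\theta,\delta)$-semistable. Let $V_+$ be its maximal vertical quotient with $\mu=\theta$, and $V_-$ its maximal vertical subsheaf with $\mu=\theta$. Either may be zero. The kernel of $\CG\to V_+$ is $\theta^+$-semistable, and $\CG/V_-$ is $\theta^-$-semistable. Lemma~\ref{lem:bog} gives
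\[ \Delta_\theta(\CG)\pm\frac{m}{2n_0}=\Delta_{\theta^\pm}(\CG)\ \ge\ -c\pm\frac{\delta}{2n_0}\,h\cdot D(V_\pm), \]
where $c$ depends only on $\theta,D,D'$. This proves (2). It also shows that $V_\pm=0$ for $\pm\delta\gg0$. The converse in (1) holds because the $\theta^\pm$-semistable sheaves of class $v$ are bounded.
\end{proof}

\subsection{Re-expansion}
Through $\Phi$ we regard $\tau$ as a polynomial in the descendents of $\CG$. For $\theta$ not on a wall, let $M^\theta(v)$ be the moduli space and put
\[ \mathsf Z^\theta(\tau)=\sum_{m,d}(-p)^mq^d\int_{[M^\theta(1,H,0,m,d)]^{\mathrm{vir}}}\tau . \]
By Lemma~\ref{lem:FM} we have $\mathsf Z^{0^+}(\tau)=\langle\tau\rangle^\pi_H$.

\begin{prop}\label{prop:wall}
There is an $N$, depending only on $H$ and $\tau$, such that for every wall $\theta$
\[ \big(1-(pq^{-\theta})^N\big)^N\big(\mathsf Z^{\theta^+}(\tau)-\mathsf Z^{\theta^-}(\tau)\big)=0 . \]
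\end{prop}
\begin{proof}
Put $x=pq^{-\theta}$, so that $p^mq^d=x^mq^{\Delta_\theta}$. We compare the coefficients of a fixed power $q^{\Delta_\theta}$. Choose $\delta_0$ which is not a value of $\nu$. Let $\mathsf L(v_0)$ be the virtual class of the $(\theta,\delta_0)$-semistable sheaves of class $v_0$.

For a given class, only finitely many critical thresholds lie between $(\theta,\delta_0)$ and $\theta^\pm$, by Lemmas~\ref{lem:GIT} and~\ref{lem:ends}. Theorem~\ref{thm:wc} writes both series as sums of terms
\begin{equation}\label{eq:term}
\big\langle[\epsilon_{w_k},[\ldots[\epsilon_{w_1},\mathsf L(v_0)]\ldots]],\ \tau\big\rangle ,
\end{equation}
where the $w_i$ are vertical with $D_i'=\theta D_i$. For $\theta^+$ the slopes of $w_1,\dots,w_k$ increase weakly and $\nu(w_1)>\delta_0$. For $\theta^-$ they decrease weakly, $\nu(w_1)<\delta_0$, and there is a sign $(-1)^k$. In both cases each group of $l$ equal slopes carries a factor $1/l!$. Equivalently, we break ties by an ordering of $\{1,\ldots,k\}$, require strict inequalities, and average over the orderings. We use the same ordering for both series.

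By Lemmas~\ref{lem:bog} and~\ref{lem:ends}(2), there are finitely many $v_0$, and finitely many $w_i$ up to tensoring with $\CO_X(h)$. Fix representatives and let $w_i$ be their twists by $\CO_X(j_ih)$. The twist adds $j_i$ to $\nu$ and multiplies the monomial by $(-x)^{j_i\,h\cdot D_i}$. It preserves $\Delta_\theta(w_i)$, which decides the order when two values of $\nu$ coincide. In the variables $n_1=j_1$ and $n_i=j_i-j_{i-1}$, the two ranges of summation are therefore
\[ \{n_i\ge a_i\text{ for all }i\}\qquad\text{and}\qquad\{n_i<a_i\text{ for all }i\}, \]
for the same integers $a_i$.

We claim that \eqref{eq:term} is a polynomial in the $n_i$, times signs $(\pm1)^{n_i}$, of degree bounded in terms of $H$ and $\tau$. Descendents of a twisted sheaf are polynomials of degree $\le2$ in the twist. For torsion sheaves we have
\[ \chi(v,w)+\chi(w,v)=-h\cdot\ch_1(v)\cdot\ch_1(w), \]
so the power of $z$ in \eqref{eq:bracket} is bounded and independent of the twists. The sign in the Euler class is $(-1)^{\chi(v,w)}$, and $\chi(v,w)$ is affine in the twists. Finally $\epsilon_{w_i}$ has degree $1$, the class $\mathsf L(v_0)$ has degree $\le1+h\cdot H$, and $k\le h\cdot H$. So only boundedly many Chern classes enter \eqref{eq:bracket}, and the claim follows.

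For a polynomial $f$, the series $\sum_{n\ge a}f(n)y^n$ and $-\sum_{n<a}f(n)y^n$ agree after multiplication by $(1-y)^{\deg f+1}$. Apply this to each $n_i$, with $y=\pm x^{h\cdot(D_i+\cdots+D_k)}$. Any sufficiently large multiple $N$ of $2n_0$ has the required property.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:elliptic}}
\textbf{Step 1.} Let $\Lambda_\theta$ be the ring of series in $p^{\pm1/2},q^{\pm1/2}$ which have, for every $c$, finitely many terms $p^mq^d$ with $d+\theta m\le c$. The intersection $\Lambda=\bigcap_\theta\Lambda_\theta$ is a domain on which $p\mapsto pq$ acts. It contains $\Theta(p^N)$, $\Theta\A$, $\Theta^2\wp$ and $\Theta^3\wp'$.

If $\theta$ is not a wall, then $\mathsf Z^\theta(\tau)\in\Lambda_\theta$, by Lemma~\ref{lem:bog} applied on both sides of $\theta$. For every wall $\theta$, the element $1-(pq^{-\theta})^N$ divides $\Theta(p^N)$ in $\Lambda$. By Proposition~\ref{prop:wall}, the series $\Theta(p^N)^N\mathsf Z^\theta(\tau)$ is independent of $\theta$, and so lies in $\Lambda$. Thus all the $\mathsf Z^\theta(\tau)$ are expansions of one element $\mathsf Z(\tau)$ of the fraction field of $\Lambda$.

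\smallskip\noindent\textbf{Step 2.} Tensoring with $\CO_X(\sigma-H)$ gives an isomorphism
\[ M^\theta(1,H,0,m,d)\cong M^{\theta+1}\big(1,H,0,\ m-H^2,\ d-m+\tfrac12H^2\big). \]
Under $\Phi$, tensoring with $\CO_X(\sigma)$ acts on $\ch(I)$ by $1-\pi^*\pi_*$. After normalizing the determinant, the isomorphism therefore acts by
\[ \ch(I)\mapsto e^{-\xi}(1-\pi^*\pi_*)\ch(I). \]
On descendents this is $e^{-\DD}$. The derivation $\DD$ is locally nilpotent, since it lowers the weight by one and the descendents with $k\ge2$ have weight $\ge0$. We conclude that
\[ \mathsf Z(\tau)(pq)=(-p)^{-H^2}q^{-H^2/2}\,\mathsf Z(e^{-\DD}\tau)(p). \]

\smallskip\noindent\textbf{Step 3.} We have $\Theta(pq)=-p^{-1}q^{-1/2}\Theta(p)$ and $\A(pq)=\A(p)-1$. Hence
\[ f(\tau)=\Theta^{-H^2}\sum_{j\ge0}\frac{(-\A)^j}{j!}\mathsf Z(\DD^j\tau) \]
is invariant under $p\mapsto pq$. It involves only integral powers of $p$, because $K_S\cdot H\equiv H^2$ modulo $2$. For suitable $N$ and large $M$, the element $\Theta^M\psi_N^Nf(\tau)$ lies in $\Lambda$ and satisfies the same difference equation as $\Theta^M$.

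A solution of that equation is determined by $M$ consecutive $p$-coefficients. So the $M$ solutions $\Theta^M\wp^j(\wp')^k$, with $k\le1$ and $2j+3k\le M$, form a basis over $\BC((q^{1/2}))$. Thus $\psi_N^Nf(\tau)$ is a polynomial in $\wp$ and $\wp'$. Both claims now follow from the inverse relation
\[ \mathsf Z(\tau)=\Theta^{H^2}\sum_{j\ge0}\frac{\A^j}{j!}f(\DD^j\tau). \]
This completes the proof. \qed

\section{Gromov--Witten theory}\label{sec:GW}

\subsection{The descendent correspondence}\label{ss:local}
For $\alpha=(a_1,\ldots,a_\ell)$, let $\tau_\alpha(\gamma)$ be the Gromov--Witten insertion $\tau_{a_1}\cdots\tau_{a_\ell}$ applied to the push-forward of $\gamma$ to the small diagonal. Pandharipande and Pixton \cite{PP} construct universal elements $\mathsf K_{k,\alpha}\in\BC[c_1,c_2,c_3]((u))$. For $k_i\ge2$ they put
\begin{equation}\label{eq:bar}
\overline{\prod_i\ch_{k_i}(\gamma_i)}=\sum_{\text{set partitions}}\pm\prod_{\text{blocks }B}\ \sum_\alpha\tau_\alpha\Big(\mathsf K_{k_B,\alpha}\prod_{i\in B}\gamma_i\Big).
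\end{equation}
Their theorem concerns toric 3-folds, equivariantly or, in the projective case, non-equivariantly. It states that the stable pairs series of $\tau$ in class $\beta$ is rational. Under $p=e^{iu}$ it equals the disconnected Gromov--Witten series of $\overline\tau$, without contracted connected components, multiplied by $(cu)^{c_1\cdot\beta}$ for a constant $c\neq0$.

Consider a product $Y\times C$ of a surface and a curve. A \emph{local insertion} is a product of descendents of classes on $Y$, coupled by the small diagonal of $C$, and weighted by $1$ or by the point class of $C$. By monodromy invariance and the invariant theory of the symplectic group, all invariants with insertions from $H^1(C)$ are linear combinations of invariants with local insertions. This device is used in \cite{ABPZ,Ob}.

In both theories the degeneration formula in the direction of $C$ holds for local insertions, if one uses the diagonal of the expanded curve \cite{LW,Ob}. For pairs this is immediate: a local insertion is an integral over the universal expanded curve, so it is a sum over the components.

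\begin{prop}\label{prop:GWPT}
The correspondence holds for $Y\times E$ if $Y$ is a projective toric surface, and equivariantly if $Y=\BC^2$.
\end{prop}
\begin{proof}
Let $\tau$ be a combination of local insertions weighted by $1$, and $\varphi$ a product of local insertions weighted by points. Fix the degree $d$ over $C$ and sum over the classes in $Y$. Choose monomials $\rho_j$ in descendents supported over a point of $C$, whose values form a basis of $H^*(\Hilb^dY)$. Put
\[ \Gamma(\varphi)_{ij}=\langle\rho_i\,e^\tau\varphi\,\rho_j\rangle^{Y\times\p^1}. \]
The matrix $\Gamma(1)$ is invertible, since its leading term is the Poincar\'e pairing. By degeneration, $\Gamma(1)$ is the pairing of two caps, and $\Gamma(\varphi)$ is the same pairing with a tube inserted. Degenerating $E$ to a cycle of two rational curves gives the trace of the tube. Hence
\begin{equation}\label{eq:trace}
\langle e^\tau\varphi\rangle^{Y\times E}=\operatorname{tr}\big(\Gamma(1)^{-1}\Gamma(\varphi)\big).
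\end{equation}

In \eqref{eq:bar}, the blocks join local insertions into connected clusters, and each cluster is again local. The curve $C$ enters only through $c_1(C)$, which has square zero and annihilates the point class. So there are local insertions $\tau',\tau''$ and a product $\varphi'$, all independent of $C$, with
\[ \overline{e^\tau\varphi}=e^{\tau'(1)+\tau''(c_1(C))}\varphi' . \]
On $\p^1$ write $c_1=[0]+[\infty]$, and absorb the two resulting factors into the transforms of $\rho_i$ and $\rho_j$. The Gromov--Witten matrices then equal those of pairs by \cite{PP}, up to the stated prefactor. In particular the Gromov--Witten caps form a basis, and \eqref{eq:trace} holds in Gromov--Witten theory too. The factor $(cu)^{2d}$ cancels in the trace.
\end{proof}

\subsection{Weights}
Give $u$ weight $-1$. Thus an element of $\QMod((u))$ has weight $w$ if its $u^j$-coefficient has weight $w+j$ for all $j$.

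By \cite{OPi}, the genus $g$ Gromov--Witten classes of $E$ with insertions in $H^{b_i}(E)$, summed over the degree, are cycle-valued quasimodular forms of weight $2g-2+\sum b_i$. The product formula \cite{B} transfers this to $Y\times E$. Descendents differ from ancestors by genus $0$ terms, which have degree $0$ over $E$ and obey the same rule. We obtain:

\begin{quote}
$(*)$ The disconnected Gromov--Witten series of $Y\times E$ in class $H$, divided by $\langle1\rangle_0$, has weight $\sum b_i$, provided marked contracted components are allowed.
\end{quote}

\begin{prop}\label{prop:weight}
Let $S$ be toric. Under $p=e^{iu}$, the series of Theorem~\ref{thm:main} lies in $\QMod((u))$ and has the stated weight.
\end{prop}
\begin{proof}
Descendents with $k\le1$ are scalars of weight $0$ or vanish, so assume $k_i\ge2$.

\smallskip\noindent\textbf{Step 1.} The matrix of \cite{PP} is defined by equating the two capped one-leg vertices of $\BC^2\times\p^1$, with descendents at a point with tangent weights $s_1,s_2,s_3$. The elements $\mathsf K_{k,\alpha}$ for $n$ insertions are its connected parts, divided by $(s_1s_2s_3)^{n-1}$. As in \cite{OOP}, we restrict to the locus $c_3=c_1c_2$. Put $s_1+s_2=0$, so that $c_1=s_3$ and $c_2=s_1s_2$. The vertex matrices remain invertible there.

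Give $s_1,s_2,s_3,u$ the degrees $1,1,0,-1$. The pairs vertex with boundary condition $\lambda$ reduces to its classical term, which has degree $\sum k_i-|\lambda|-\ell(\lambda)$. By Mumford's relation, the genus $g$ part of the Gromov--Witten vertex with $\ell$ insertions depends on $s_1,s_2$ only through $(s_1s_2)^{g-1+\ell}$. With its normalizing factor $u^{|\lambda|+\ell(\lambda)}$, that vertex has degree $2\ell-|\lambda|-\ell(\lambda)$. Hence, modulo $c_3-c_1c_2$, the coefficient of $c_1^ac_2^j$ in $\mathsf K_{k,\alpha}$ is a constant times
\begin{equation}\label{eq:upower}
u^{2j+2\ell(\alpha)-2-\sum(k_i-2)} .
\end{equation}

\smallskip\noindent\textbf{Step 2.} From now on we work modulo $c_3$ and $c_1c_2$. These vanish on $S\times E$, and on $\BC^2\times E$ with the anti-diagonal action.

A contracted component of genus $g$ then has Hodge integrand $\pm u^{2g-2}c_2^g\lambda_g$. Integrating it out merges the blocks which it meets into one block; any loop gives a factor $c_3=0$. This operation preserves the rule \eqref{eq:upower}, if we allow $\tau_\emptyset(\gamma)=\int\gamma$. So does the replacement of $\ch$ by $\tch$. By inclusion--exclusion, the series of $\prod\tch_{k_i}(\gamma_i)$ is therefore given by a universal formula of the shape \eqref{eq:bar}, obeying \eqref{eq:upower}, in the Gromov--Witten theory of $(*)$.

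Write the factor of a block $B$ as $\sum_j\mathsf N_j(B)$, where $\mathsf N_j$ collects the terms with $c_2^j$. The small diagonal adds $2\ell(\alpha)-2$ to the degree along $E$. By $(*)$ and \eqref{eq:upower}, $\mathsf N_j(B)$ contributes weight
\[ \sum_{i\in B}(k_i-2+b_i)-2j . \]
The prefactor $u^{-K_S\cdot H}$ has weight $K_S\cdot H$. On $S\times E$ we have $c_2^2=0$, so it remains to prove that $\mathsf N_1=0$. Note that $\mathsf N_1$ does not involve $c_1$.

\smallskip\noindent\textbf{Step 3.} We test the formula on $\BC^2\times E$ with weights $(s,-s)$. Only $m=0$ contributes, and the pairs are pulled back from $\Hilb^d(\BC^2)$; compare \cite{OSc}. So descendents of $1$ vanish. Let $Q_k$ be the shifted symmetric functions defined by $\sum_ie^{x(\lambda_i-i+1/2)}=\sum_kQ_k(\lambda)x^{k-1}$. At the fixed point $\lambda$,
\[ \sum_k\tch_k(\sigma)x^k=\frac1{s^2}\Big(1-\frac{s^2x^2}{24}\Big)\frac{\sinh(sx/2)}{sx/2}\sum_kQ_k(\lambda)(sx)^k . \]
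Thus $\tch_k(\sigma)$ is a combination of $Q_k,Q_{k-4},Q_{k-6},\ldots$, with no term $Q_{k-2}$. By Bloch and Okounkov \cite{BO}, the $q$-average of $\prod Q_{k_i}$ has weight $\sum k_i$. So the pairs series has no component of weight two below the expected one. In other words, the sum of the terms with one factor $\mathsf N_1$ and all other factors $\mathsf N_0$ vanishes.

Suppose $\mathsf N_1(k_1,\ldots,k_n)\neq0$ with $n$ minimal. Insert $\tch_{k_2}(1)\cdots\tch_{k_n}(1)$ and any monomial in the $\tch_k(\sigma)$. A block contains at most one $\sigma$, since $\sigma^2=0$. So the block carrying $\mathsf N_1$ consists of all the descendents of $1$ and of one $\sigma$, and the other blocks are singletons.

The singletons $\mathsf N_0(k)(\sigma)$ freely generate the ring of the $\tau_a(\sigma)$, because their leading terms are non-zero multiples of $\tau_{k-2}(\sigma)$. Let $\partial$ be the derivation of this ring which sends $\mathsf N_0(k)(\sigma)$ to $\mathsf N_1(k,k_2,\ldots,k_n)(\sigma)$. By \cite{OkP}, the ring is that of shifted symmetric functions, and the degree $d$ invariant is the sum over partitions of $d$. The vanishing therefore says
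\[ \sum_{|\lambda|=d}(\partial f)(\lambda)=0\qquad\text{for all $f$ and $d$.} \]
Tangent vectors at distinct points are linearly independent as functionals. So $\partial f$ vanishes at every partition, and $\partial=0$. This contradicts $\mathsf N_1(k_1,\ldots,k_n)\neq0$.
\end{proof}

\subsection{Toric del Pezzo surfaces}

\begin{prop}\label{prop:dP}
Theorems~\ref{thm:main} and~\ref{thm:HAE} hold if $S$ is a toric del Pezzo surface.
\end{prop}
\begin{proof}
Let $\tau$ be as in Theorem~\ref{thm:main}. By Theorem~\ref{thm:pi} and Proposition~\ref{prop:elliptic} there is a finite expansion
\[ \Theta^{-H^2}\psi_N^N\,Z_H(\tau)=\sum_{i,j\ge0,\ k\in\{0,1\}}f_{ijk}(q)\,\A^i\wp^j(\wp')^k . \]
Expand in $u$. By Proposition~\ref{prop:weight} we obtain a linear system for the $f_{ijk}$ whose matrix and right side have entries in $\QMod$.

We claim that the matrix is injective outside a subset of codimension $2$ in $\operatorname{Spec}\QMod$. At a point of this space, $\wp$ is a Weierstrass function of $z=iu$, and $\A=\zeta(z)-2G_2z$. If the discriminant is non-zero, then $\A$ has a non-zero quasi-period by Legendre's relation. At a general point of the discriminant, $\wp$ is rational in some $e^{az}$, and $\A$ is such a function plus a non-zero multiple of $z$. In both cases $\A$ is transcendental over $\BC(\wp,\wp')$. This proves the claim.

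By Cramer's rule the $f_{ijk}$ are rational functions on $\operatorname{Spec}\QMod$, regular in codimension $1$. So they lie in $\QMod$. The system is homogeneous for the weight, and hence so is its unique solution. This proves Theorem~\ref{thm:main}. Theorem~\ref{thm:HAE} is the second claim of Proposition~\ref{prop:elliptic}.
\end{proof}

\section{Arbitrary surfaces}\label{sec:all}

\subsection{Overview}
Call $S$ \emph{good} if Theorems~\ref{thm:main} and~\ref{thm:HAE} hold for it. The property is invariant under deformation. We show that minimal surfaces are good and that blowing up preserves goodness.

We use gluing formulas which involve only absolute invariants. In a degeneration of $S$, the class $c_2(X)$ extends as $c_2$ of the logarithmic tangent bundle. So the formulas hold for modified as well as for ordinary descendents.

They also hold if the Chern character on the universal expanded target is replaced by $\ch+\varepsilon(\xi+\pi^*\pi_*)\ch$, with $\varepsilon^2=0$. Theorem~\ref{thm:HAE} says that this replacement acts on the series by the ring homomorphism $1+\varepsilon\frac d{d\A}$. It is therefore inherited through these formulas, and we only need to follow Theorem~\ref{thm:main}.

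\subsection{Gluing}
Let $C\subset S$ be a non-singular connected curve, and let $\iota:C\times E\to X$ be the inclusion. Fix a K\"unneth basis of $H^*(C\times E)$. For a partition $j=\{(k_a,\gamma_a)\}$ weighted by this basis put
\[ \rho_j=\prod_{(k_a,\gamma_a)\neq(1,1)}\ch_{k_a+1}(\iota_*\gamma_a). \]
Here $\ch=\tch$, because $c_2(X)\cdot\iota_*\gamma=0$. The corresponding tautological classes with $|j|=k$ form a basis of $H^*(\Hilb^k(C\times E))$, since they are triangular with respect to the Nakajima basis \cite{LQW}.

Let $S$ degenerate to $S_1\cup_CS_2$, and assume the classes in $\tau$ extend over the total space. Let $R$ be the projective completion of the normal bundle of $C$. Let $\Gamma_{ji}=\langle\rho_j\,e^\tau\rho_i\rangle^R$, with $\rho_j$ and $\rho_i$ placed on the two sections. In every bracket we sum, with Novikov variables, over the classes which meet the curve carrying $\rho_i$ with multiplicity $|i|$. Then
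\begin{equation}\label{eq:glue}
\langle e^\tau\rangle^S=\sum_{i,j}\langle e^\tau\rho_i\rangle^{S_1}\,(\Gamma^{-1})_{ij}\,\langle\rho_j\,e^\tau\rangle^{S_2}.
\end{equation}
This is a descendent form of the double point relation of \cite{LP}.

To prove it, let $\mathsf u_1,\mathsf u_2$ be the relative classes of $S_1,S_2$, with values in the cohomology of the Hilbert schemes of $C\times E$. Let $\mathsf c_i$ and $\mathsf c_j'$ be the classes of $R$ relative to one section, with $\rho_i$ or $\rho_j$ on the other. By the degeneration formula \cite{LW}, the four series in \eqref{eq:glue} are the pairings $(\mathsf u_1,\mathsf u_2)$, $(\mathsf u_1,\mathsf c_i)$, $(\mathsf c'_j,\mathsf c_i)$ and $(\mathsf c_j',\mathsf u_2)$. The leading terms of $\mathsf c_i$ and $\mathsf c_j'$ are the tautological classes above. So both families are bases, and \eqref{eq:glue} is linear algebra.

\subsection{Ruled surfaces}

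\begin{lemma}\label{lem:ruled}
Every $\p^1$-bundle over a curve $C$ is good, and so is its blow-up at one point.
\end{lemma}
\begin{proof}
For $C=\p^1$ these surfaces deform to toric del Pezzo surfaces. Let $C$ have genus $g\ge1$, and let $f$ be the class of a fiber of the ruling.

The wedge product of non-zero holomorphic $1$-forms on $C$ and $E$ is a $2$-form on $X$. Its kernel is tangent to the ruling. It defines a cosection of the obstruction sheaf, which is surjective at every pair with a component dominating $C$. So the virtual class vanishes unless $H\cdot f=0$ \cite{KL}.

We sum over the classes with $H\cdot f=0$. For these, the degeneration formula in the direction of $C$ is multiplicative. First let $S=C\times\p^1$, and use local insertions with $Y=\p^1\times E$, as in Section~\ref{ss:local}. Degenerate $C$ to two rational curves meeting in $g+1$ points, and cap off both. This gives
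\begin{equation}\label{eq:genus}
\langle e^\tau\varphi\rangle^{C\times\p^1}=\langle e^\tau\varphi\rangle^{\p^1\times\p^1}\cdot\big(\langle e^\tau\rangle^{\p^1\times\p^1}\big)^{-g}.
\end{equation}
Weights are additive and all indices are $0$. So $C\times\p^1$ is good.

Up to deformation, each remaining surface degenerates to the union of $C\times\p^1$ and a toric del Pezzo surface along a fiber of the ruling. Its cohomology extends over the total space. Now apply \eqref{eq:glue}. Only the empty partition occurs, and $\Gamma$ is a scalar series with leading term $\langle1\rangle_0$.
\end{proof}

\begin{lemma}\label{lem:det}
Let $C$ have positive genus and even self-intersection. Then $\Gamma$ is block diagonal with respect to $k=|i|$. Divide $\Gamma$ by $\langle1\rangle^R_0$ and omit the Novikov variables. Then each block is invertible over $\MQJ$.
\end{lemma}
\begin{proof}
The surface $R$ deforms to $C\times\p^1$. Only the classes $kf$ contribute, which gives the block structure. The entries lie in $\MQJ$ by Lemma~\ref{lem:ruled}. Since $\tau$ is nilpotent we may put $\tau=0$. We show that the determinant of a block is constant.

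For $\gamma\in H^a(C)\otimes H^*(\p^1)\otimes H^b(E)$ put $\mathsf e(\gamma)=a-b$. We claim that $Z_{kf}(\prod\ch_{k_i}(\gamma_i))$ vanishes if $\sum\mathsf e(\gamma_i)>0$, and is independent of $q$ if $\sum\mathsf e(\gamma_i)=0$.

By \eqref{eq:genus} it suffices to prove the claim for $C=\p^1$. There we pass to Gromov--Witten theory by Proposition~\ref{prop:GWPT}; the rule \eqref{eq:bar} does not decrease $\sum\mathsf e$. A connected curve maps to a point of $C$. So its insertions have $\sum a\le2$, and in case of equality the obstruction bundle contributes $\lambda_g$. Apart from the unmarked curves counted by $\langle1\rangle_0$, translation and monodromy on $E$ force $\sum b\ge2$. Finally, $\lambda_g$ annihilates the Gromov--Witten classes of $E$ in positive degree. This proves the claim.

The two sections of $R$ have classes $[C\times\pt]\pm\frac12C^2f$, and $\mathsf e(f)=2$. Let $\mathsf e_j=\sum_a\mathsf e(\gamma_a)$. By the claim, $\Gamma_{ji}$ vanishes if $\mathsf e_i+\mathsf e_j>0$, and is independent of $q$ if $\mathsf e_i+\mathsf e_j=0$. Poincar\'e duality on $C\times E$ gives $\sum_{|j|=k}\mathsf e_j=0$. So only entries with $\mathsf e_i+\mathsf e_j=0$ enter the determinant.

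The determinant is thus a non-zero homogeneous element of $\MQJ$ which is independent of $q$. Its expansion in $u$ is then a monomial. Since it is rational in $p^{1/2}$, it is constant.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:HAE}}
\textbf{Step 1.} Assume $K_S$ is nef. The virtual dimension is then at most $0$. For $H\neq0$ all invariants vanish by Section~\ref{ss:remarks}. For $H=0$, only $m=0$ and descendents of degree $0$ contribute. Among these, the only non-constant one is $\tch_2(\sigma)=d-e(S)/24$, up to scale. With $\eta$ the Dedekind function,
\[ Z_0\big(\tch_2(\sigma)^n\big)=\eta^{e(S)}\Big(q\frac d{dq}\Big)^n\eta^{-e(S)} \]
is quasimodular of weight $2n$. Both sides of Theorem~\ref{thm:HAE} vanish, since $\DD\,\tch_2(\sigma)=\ch_3(1)=m$. So $S$ is good.

\smallskip\noindent\textbf{Step 2.} Let $S$ be good, and let $S'$ be its blow-up at a point $x$, with exceptional class $e$. Choose a non-singular connected curve $C$ through $x$, of positive genus and even self-intersection. Deformation to the normal cone of $C$ degenerates $S'$ to $S\cup_CR'$, where $R'$ is the blow-up of $R$ at a point. All cohomology classes of $S'$ extend over the total space.

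Let $H=H_0-le$, with $H_0$ pulled back from $S$, and put $k=H_0\cdot C$. Only classes of degree $0$ over $C$ contribute on $R$ and $R'$. So \eqref{eq:glue} becomes
\[ Z^{S'}_H(e^\tau)=\sum_{|i|=|j|=k}Z^S_{H_0}(e^\tau\rho_i)\,(\Gamma^{-1})_{ij}\,Z^{R'}_{kf-le}(\rho_j\,e^\tau), \]
with $\Gamma$ normalized as in Lemma~\ref{lem:det}. By Lemmas~\ref{lem:ruled} and~\ref{lem:det}, the right side lies in $\MQJ$.

Its index is $\frac12(H_0^2-l^2)=\frac12H^2$. The weights of $\rho_i$ and $\rho_j$ cancel against $\Gamma^{-1}$. The canonical classes contribute
\[ K_S\cdot H_0+2k+(l-2k)=K_{S'}\cdot H . \]
So $S'$ is good.

\smallskip\noindent\textbf{Step 3.} Every non-singular projective surface is an iterated blow-up of $\p^2$, of a $\p^1$-bundle over a curve, or of a surface with nef canonical class. These are good by Proposition~\ref{prop:dP}, Lemma~\ref{lem:ruled} and Step 1. By Step 2, every surface is good. \qed

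\end{document}
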